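\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title[Non-vanishing of triple product $L$-functions]{On the non-vanishing of triple product $L$-functions in the depth aspect}
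\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $k$ which is ordinary at a prime $p$, and let $k_1+k_2\le k$. We prove that $L(\frac12,f\times g\times h)\neq0$ for almost all pairs of newforms $g,h$ of weights $k_1,k_2$ and level dividing $Np^n$: among the $\asymp p^{2n}$ pairs there are $O(p^{3n/2})$ exceptions. All characters are trivial, $N$ is any integer prime to $p$ and to the level of $f$, and there is no residual hypothesis. We use $p$-adic interpolation to reduce the problem to finding one non-zero period on each product of two components of big Hecke algebras. Such a period is then produced by an ergodic argument which needs no trace formula for the components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For holomorphic newforms $f,g,h$ with trivial characters, let $L(s,f\times g\times h)$ be the triple product $L$-function, with centre $s=\frac12$. In a family with root number $+1$, the central value is expected to be non-zero outside a set of density zero. From an exact first moment, Feigon and Whitehouse obtained the following lower bound.

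\begin{thm}[{\cite[Section 5]{FW}}]
Let $q$ be a large prime and let $f$ be a newform of weight $2$ and level $q$. Then $L(\frac12,f\times g\times h)\ne0$ for $\gg_\epsilon q^{3/4-\epsilon}$ pairs $(g,h)$ of newforms of weight $2$ and level $q$.
\end{thm}

Guan \cite{Gu} extended their work to higher weights. There are $\asymp q^2$ pairs, so the proportion obtained in this way tends to zero. We establish the expected density one statement, with a power saving, when $f$ is fixed and the levels of $g$ and $h$ grow through the powers of a prime.

Let $f$ be a newform of weight $k$ on $\Gamma_0(N_f)$, let $p\nmid N_f$ be a prime, and let $N$ be prime to $pN_f$. Let $k_1,k_2\ge2$ be even integers with $k_1+k_2\le k$. Write $\cF_i(n)$ for the set of newforms of weight $k_i$, trivial character and level dividing $Np^n$, and put $\cF_i=\bigcup_n\cF_i(n)$. Then $|\cF_i(n)|\asymp p^n$ for large $n$. For every $(g,h)\in\cF_1\times\cF_2$, all local root numbers of $f\times g\times h$ equal $+1$ \cite{Pr}.

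\begin{thm}\label{main}
Assume that $a_p(f)$ is a unit at some prime above $p$.
\begin{enumerate}
\item The number of pairs $(g,h)\in\cF_1(n)\times\cF_2(n)$ with $L(\frac12,f\times g\times h)=0$ is $O(p^{3n/2})$.
\item There is a set $\cE\subseteq\cF_2$ with $|\cE\cap\cF_2(n)|=O(p^{n/2})$ such that, for each $h\in\cF_2\setminus\cE$, the number of $g\in\cF_1(n)$ with $L(\frac12,f\times g\times h)=0$ is $O_h(p^{n/2})$.
\end{enumerate}
\end{thm}

For example, $\Delta$ is ordinary at $11$. Hence $L(\frac12,\Delta\times g\times h)\ne0$ for all but a proportion $O(11^{-n/2})$ of the pairs of weight two newforms of level dividing $11^n$. Density one theorems are known for some families of degree two, such as cyclotomic twists \cite{Ro} and level one forms of growing weight \cite{Xu}. For the degree eight family above, we have not found even a positive proportion statement in the literature.

The proof rests on a non-vanishing theorem for subfamilies about which almost nothing is assumed. We identify a newform with the automorphic representation $\pi$ of $\mathrm{PGL}_2(\A)$ that it generates. Let $K(n)\subset\mathrm{PGL}_2(\Z_p)$ be the principal congruence subgroup of level $p^n$. For $\cW\subseteq\cF_i$ and $n\geq2$, put
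\[R_n(\cW)=\bigoplus_{\pi\in\cW}\pi_p^{K(n)}.\]
This is a representation of the group $K(2)/K(n)$, whose order is $p^{3n-6}$.

\begin{defn}\label{thick}
The set $\cW$ is \emph{thin} if $\dim R_n(\cW)=O(p^{2n})$. It is \emph{thick} if there is an integer $c$ such that, for all $n$, the representation $R_n(\cW)^{\oplus c}$ contains a subrepresentation of codimension $O(p^{2n})$ of the regular representation of $K(2)/K(n)$.
\end{defn}

\begin{thm}[Theorem \ref{product}]\label{introproduct}
If $\cW_1\subseteq\cF_1$ and $\cW_2\subseteq\cF_2$ are thick, then $L(\frac12,f\times g\times h)\ne0$ for some $(g,h)\in\cW_1\times\cW_2$. Here $f$ need not be ordinary.
\end{thm}

A non-zero $p$-adic analytic function has few zeros, so it is natural to attack Theorem \ref{main} with a $p$-adic $L$-function. This meets three obstacles.

\begin{itemize}
\item \textbf{Infinite slope.} The usual triple product $p$-adic $L$-functions \cite{HT,Hs} live on Hida families, which miss almost all members of $\cF_i$.
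\item \textbf{Many components.} The big Hecke algebra sees all of $\cF_i$, but it is reducible in general. One non-zero value gives information about only one product of components.
\item \textbf{No trace formula.} The forms on a given component are singled out by a $p$-adic condition. We have no formula for a moment over them.
\end{itemize}

The proof accordingly has three parts.

1) \textbf{Interpolation.} Loeffler \cite{Lo} observed that in Hida's construction only the dominant form has to be ordinary, and obtained $p$-adic $L$-functions on universal deformation spaces under residual hypotheses. We use his idea, with arbitrary tame test vectors, to show that the pairs with vanishing period are exactly the common zeros of a set of $p$-adic analytic functions (Proposition \ref{interpolation}).

2) \textbf{A dichotomy, one variable at a time.} We measure closed sets by the rank of a module over the Iwasawa algebra of $K(2)$. As in the work of Calegari and Emerton \cite{CE}, Harris's estimate \cite{Ha} turns rank zero into a power saving. Treating the two variables in turn, we find that a closed set of pairs either is small or contains a product of thick sets (Proposition \ref{dichotomy}).

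3) \textbf{Products of thick sets.} To exclude the second case, we multiply the two spectral kernels and pass to a limit measure. Ratner's theorem isolates the part of this measure carried by Hecke correspondences. A quantum ergodicity argument computes that part, and a positivity argument shows that it cannot annihilate $f$. Unipotent dynamics was applied to non-vanishing by Vatsal \cite{Va} and Cornut \cite{Co}, and to averages of periods by Nelson and Venkatesh \cite{NV}. Our Lemma \ref{QE} is a variant of the commutator arguments used for regular graphs in \cite{An}.

\begin{rem}
We do not prove that $\cE$ is empty, and we do not make the implied constants effective. Ordinarity of $f$ and the inequality $k_1+k_2\le k$ are both essential to the interpolation step.
\end{rem}

Section \ref{sec2} contains the Iwasawa theory and the dichotomy. Section \ref{sec3} constructs the $p$-adic functions. Section \ref{sec4} proves Theorem \ref{introproduct}, and Section \ref{sec5} deduces Theorem \ref{main}. The results we quote on trilinear forms and unipotent flows are stated in Appendix \ref{app}.

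\subsection{Notations}
Put $G=\mathrm{PGL}_2$, $K_\ell=G(\Z_\ell)$, $\cK=K(2)$ and $V_n=[K_p:K(n)]\asymp p^{3n}$. We write
$a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and
$\mathbf n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, and $K_0(\cdot)$ for the usual Hecke congruence subgroups. Let $X=G(\Q)\backslash G(\A)$. Haar measures are chosen so that $X$ and all $K_\ell$ have volume one. Let $H$ be the restricted product of the $G(\Q_v)$ over $v\ne p$, including $v=\infty$.

Let $\tau$ be the representation generated by $f$, let $S$ be the set of primes dividing $NN_f$, and put $t=(k-k_1-k_2)/2$. By Deligne's theorem, $\tau$ and the members of $\cF_i$ are tempered at every place. Put $d_n(\pi)=\dim\pi_p^{K(n)}$.

We fix an isomorphism $\mathbb C\cong\Qp$; when $f$ is ordinary, we choose it so that $a_p(f)$ is a unit. The letter $\cO$ denotes the ring of integers of a finite extension of $\Q_p$ in $\Qp$. Implied constants may depend on the fixed data, but not on $n$.

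\section{Closed sets of newforms}\label{sec2}

Here we show that a set of newforms cut out by $p$-adic Hecke operators is either thin or thick. We then derive the two-variable statement needed in Section \ref{sec5}.

\subsection{Iwasawa modules}
Let $d\in\{1,2\}$ and $\Lambda=\cO[[\cK^d]]$. Since $\cK^d$ is uniform, $\Lambda$ is a noetherian domain \cite[Chapter 7]{DDMS}. Ranks are taken over its skew field of fractions. A module is torsion, or torsion-free, over $\Lambda$ if and only if it is so over $\Z_p[[\cK^d]]$.

For a $\Lambda$-module $Q$ and $n=(n_1,\dots,n_d)$ with $n_i\ge2$, let $Q_n$ be the coinvariants of $Q$ under $\prod_iK(n_i)$, tensored over $\cO$ with $\Qp$. Thus $\Lambda_n$ is the regular representation. The next lemma is Harris's estimate (\cite{Ha}, \cite[Theorem 2.1]{BLLS}), with unequal levels allowed.

\begin{lem}\label{Harris}
Let $Q$ be finitely generated of rank $\rho$, and put $\epsilon_n=p^{-\min n_i}$. Then
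\[\dim Q_n=(\rho+O(\epsilon_n))\dim\Lambda_n.\]
If $\rho>0$, then $Q_n$ surjects onto a subrepresentation of $\Lambda_n$ of codimension $O(\epsilon_n\dim\Lambda_n)$.
\end{lem}

\begin{proof}
By clearing denominators, we obtain maps $\Lambda^\rho\to Q$ and $Q\to\Lambda^\rho$ with torsion cokernels. Since coinvariants are right exact, it suffices to prove the first assertion for torsion modules. We may then assume that $Q=\Lambda/\Lambda b$, where $b$ has non-zero image in $\mathbb F[[\cK^d]]$ and $\mathbb F$ is the residue field of $\cO$.

The graded ring of $\mathbb F[[\cK^d]]$ for the augmentation filtration is a polynomial ring in the symbols $X_{ij}$ of $\gamma_{ij}-1$, where $\gamma_{i1},\gamma_{i2},\gamma_{i3}$ generate the $i$-th factor \cite[Theorem 7.24]{DDMS}. We have $\gamma_{ij}^{p^{n_i-2}}\in K(n_i)$. Hence $\dim Q_n$ is at most the number of monomials which have degree less than $p^{n_i-2}$ in each $X_{ij}$ and are not divisible by the leading monomial of the symbol of $b$. This number is $O(\epsilon_n\dim\Lambda_n)$.
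\end{proof}

\subsection{Completed modular symbols}
In this subsection and the next, we fix $i$ and write $\cF=\cF_i$. Let $\T_n$ be the Hecke algebra over $\Z_p$ generated by the operators $T_m$, with $m$ prime to $pNN_f$, on cusp forms of weight $k_i$ and level $K_0(N)K(n)$. It is reduced and finite free over $\Z_p$. Its $\Qp$-points are the $\pi\in\cF$ with $d_n(\pi)\ne0$, where $\pi(T_m)=a_m(\pi)$. Put $\T=\varprojlim\T_n$.

\begin{prop}\label{module}
There is a finitely generated $\Z_p[[\cK]]$-module $M$, with a commuting continuous action of $\T$, and there are equivariant surjections
\[M_n\longrightarrow\bigoplus_{\pi\in\cF}\bigl(\pi_p^{K(n)}\bigr)^{\oplus m(\pi)}\]
whose kernels have dimension $O(p^{2n})$. The positive integers $m(\pi)$ are bounded and do not depend on $n$.
\end{prop}

\begin{proof}
Let $\Gamma=\mathrm{PSL}_2(\Z)$, let $\Delta_0$ be the group of degree zero divisors on $\mathbb P^1(\Q)$, and let $W=\mathrm{Sym}^{k_i-2}\Z_p^2\otimes\det^{1-k_i/2}$. Write $K^p$ for the prime-to-$p$ part of $K_0(N)$, and put
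\[\mathcal S=\bigl(\Delta_0\otimes W\otimes\Z_p[[G(\widehat\Z)/K^p]]\bigr)_\Gamma.\]
As $\Delta_0$ is a cyclic $\Z[\Gamma]$-module, $\mathcal S$ is finitely generated over $\Z_p[[\cK]]$.

The space $\mathcal S_n$ is dual to the compactly supported $H^1$ of the modular curve of level $K^pK(n)$ with coefficients in the dual of $W\otimes\Qp$ \cite[Proposition 4.2]{AS}. By Eichler--Shimura and Manin--Drinfeld, it is the direct sum of an Eisenstein part and a cuspidal part, both defined over $\Q_p$. The dimension of the first is at most the number of cusps, which is $O(p^{2n})$. The second is the sum in the statement, with $m(\pi)=2\dim(\pi_\fin^{p})^{K^p}$.

Let $L_n$ be the image of $\mathcal S$ in the cuspidal quotient, and put $M=\varprojlim L_n$. The algebra $\T_n$ acts on $L_n$, so $\T$ acts on $M$. By compactness, $\mathcal S\to M$ is surjective. The surjections $\mathcal S_n\to M_n\to L_n\otimes\Qp$ give the result.
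\end{proof}

In particular, $R_n(\cF)$ embeds in a bounded number of copies of the regular representation of $\cK/K(n)$.

\subsection{Minimal closed sets}
We call $Z\subseteq\cF$ \emph{closed} if, for some $\cO$, it is the zero set $Z(J)$ of an ideal $J\subseteq\T\otimes\cO$. The intersection of two closed sets is closed. Write $M_\cO=M\otimes\cO$, and let $\delta(Z)$ be the rank of $M_\cO/JM_\cO$ over $\cO[[\cK]]$. Lemma \ref{Harris} and Proposition \ref{module} give
\begin{equation}\label{density}
\sum_{\pi\in Z}m(\pi)d_n(\pi)=\delta(Z)\,p^{3n-6}+O(p^{2n}).
\end{equation}
So the integer $\delta(Z)$ depends only on $Z$. If $\delta(Z)=0$, then $Z$ is thin. If $\delta(Z)>0$, then $Z$ is thick, by the last assertion of Lemma \ref{Harris}.

We call a closed set \emph{minimal} if it is thick and all its proper closed subsets are thin. These sets take the place of the geometric components of $\operatorname{Spec}\T$.

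\begin{lem}\label{minimal}
Every thick closed set contains a minimal one, and there are only finitely many minimal sets.
\end{lem}

\begin{proof}
Inside a given thick closed set, choose a closed set $Z=Z(J)$ for which $\delta(Z)$ is positive and as small as possible. Let $Q$ be the maximal torsion-free quotient of the $\cO[[\cK]]$-module $M_\cO/JM_\cO$. Let $J^*\supseteq J$ be the annihilator of $Q$ in $\T\otimes\cO$, and put $Z^*=Z(J^*)$. Since $M_\cO/J^*M_\cO$ surjects onto $Q$, we have $\delta(Z^*)=\delta(Z)$.

Let $Y\subseteq Z^*$ be closed and not thin. Write $Y=Z(J')$ with $J\subseteq J'\subseteq\T\otimes\cO'$ and $\cO'\supseteq\cO$. By the choice of $Z$, we have $\delta(Y)=\delta(Z)$. Thus $J'M_{\cO'}/JM_{\cO'}$ is torsion, and $J'$ kills the torsion-free module $Q\otimes_\cO\cO'$. As $\cO'$ is free over $\cO$, this gives $J'\subseteq J^*\otimes_\cO\cO'$, so $Y=Z^*$. Hence $Z^*$ is minimal.

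Distinct minimal sets have thin intersection. By \eqref{density}, there are at most $\delta(\cF)$ of them.
\end{proof}

\subsection{Two variables}
We restore the index $i$. An element of $(\T_1\widehat\otimes\T_2)\otimes\cO$ defines a function on $\cF_1\times\cF_2$.

\begin{prop}\label{dichotomy}
Let $Z\subseteq\cF_1\times\cF_2$ be the zero set of an ideal $I\subseteq(\T_1\widehat\otimes\T_2)\otimes\cO$. Assume that $Z$ contains no product of two minimal sets.
\begin{enumerate}
\item There is a thin set $\cE\subseteq\cF_2$ such that $\{\pi_1:(\pi_1,\pi_2)\in Z\}$ is thin for every $\pi_2\notin\cE$.
\item We have $\sum_{(\pi_1,\pi_2)\in Z}d_n(\pi_1)d_n(\pi_2)=O(p^{5n})$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Enlarge $\cO$ so that all minimal subsets of $\cF_1$ are defined over it. Let $\cW$ be one of them. We claim that $\cE_\cW=\{\pi_2:\cW\times\{\pi_2\}\subseteq Z\}$ is closed.

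For $\pi_1\in\cW$, choose an $\cO$-basis $(\varepsilon_j)$ of $\pi_1(\T_1\otimes\cO)$. For $\cL\in I$, write $(\pi_1\otimes1)(\cL)=\sum_j\varepsilon_j\otimes t_j$ with $t_j\in\T_2\otimes\cO$. Every conjugate $\sigma\pi_1$ of $\pi_1$ over $\cO[1/p]$ lies in $\cW$, and the matrix $(\sigma\varepsilon_j)_{\sigma,j}$ is invertible. So $\cL(\sigma\pi_1,\pi_2)=0$ for all $\sigma$ if and only if $\pi_2(t_j)=0$ for all $j$. Letting $\pi_1$ and $\cL$ vary proves the claim.

By hypothesis and Lemma \ref{minimal}, $\cE_\cW$ is thin. Let $\cE$ be the union of these finitely many sets. For $\pi_2\notin\cE$, the fibre of $Z$ over $\pi_2$ is closed and contains no minimal set, so it is thin.

(2) Let $Q$ be the quotient of $(M_1\widehat\otimes M_2)\otimes\cO$ by $I$. It is finitely generated over $\cO[[\cK^2]]$; let $\rho$ be its rank. By Proposition \ref{module},
\[\dim Q_{(n_1,n_2)}=\sum_{(\pi_1,\pi_2)\in Z}\prod_{i=1}^2m(\pi_i)d_{n_i}(\pi_i)+O(p^{3n_1+2n_2}+p^{2n_1+3n_2}).\]
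Fix $n_2$. The terms with $\pi_2\in\cE$ contribute $O(p^{3n_1+2n_2})$. Only finitely many other $\pi_2$ occur, and by (1) they contribute $O_{n_2}(p^{2n_1})$. Letting $n_1\to\infty$ in Lemma \ref{Harris}, we get $\rho=O(p^{-n_2})$. Hence $\rho=0$. Now apply Lemma \ref{Harris} with $n_1=n_2=n$.
\end{proof}

\section{Interpolation of the trilinear period}\label{sec3}

In this section we separate each pair with non-zero period from all pairs with zero period by a $p$-adic analytic function. No explicit interpolation formula is required.

\subsection{Brackets and null pairs}
Let $S_k$ be the space of holomorphic cusp forms of weight $k$ on $X$, of all levels. It is the direct sum of the finite parts of the cuspidal representations of weight $k$. A form $\Phi\in S_k$ is determined by the classical forms
\[\Phi_u(x+iy)=y^{-k/2}\Phi\bigl(\mathbf n(x)a(y)a(u)\bigr)=\sum_{\xi\in\Q_{>0}}c_\Phi(\xi u)e^{2\pi i\xi(x+iy)},\qquad u\in\widehat\Z^\times.\]
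This defines a function $c_\Phi$ on $\A_\fin^\times$. On each irreducible summand, $\Phi\mapsto|\cdot|^{k/2}c_\Phi$ is the Kirillov model.

We recall the following from \cite[Section 2]{JL}. The Kirillov model of an infinite-dimensional irreducible representation $\pi_\ell$ contains $\cC=C_c^\infty(\Q_\ell^\times)$. The quotient $\pi_\ell/\cC$ is the Jacquet module, and $\cC$ is spanned by the vectors $\mathbf n(b)v-v$ with $v\in\cC$. No non-zero vector of $\pi_\ell$ is fixed by all $\mathbf n(b)$.

Let $R$ be the Maass--Shimura raising operator, and put $b_j=\binom{t+k_1-1}{t-j}\binom{t+k_2-1}{j}$. The Rankin--Cohen bracket
\[[\Phi,\Psi]=\sum_{j=0}^t(-1)^jb_j\,R^j\Phi\cdot R^{t-j}\Psi\]
is a $G(\A_\fin)$-equivariant map $S_{k_1}\otimes S_{k_2}\to S_k$. Its coefficients are
\begin{equation}\label{bracket}
c_{[\Phi,\Psi]}(\xi u)=\sum_{\xi_1+\xi_2=\xi}\ \sum_{j=0}^t(-1)^jb_j\,\xi_1^j\xi_2^{t-j}c_\Phi(\xi_1u)c_\Psi(\xi_2u).
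\end{equation}
For $(\pi_1,\pi_2)\in\cF_1\times\cF_2$, the bracket followed by projection to $\tau$ is a map
$\beta:\pi_{1,\fin}\otimes\pi_{2,\fin}\to\tau_\fin$. We call the pair \emph{null} if $\beta=0$.

\begin{lem}\label{null}
The pair $(\pi_1,\pi_2)$ is null if and only if $\int_XR^t\Phi\cdot\Psi\cdot\overline\varphi=0$ for all $\Phi\in\pi_1\cap S_{k_1}$, $\Psi\in\pi_2\cap S_{k_2}$ and $\varphi\in\tau\cap S_k$. If $L(\frac12,\tau\times\pi_1\times\pi_2)=0$, then the pair is null.
\end{lem}

\begin{proof}
The holomorphic form $\varphi$ is orthogonal to the image of $R$. By the Leibniz rule,
\[\langle[\Phi,\Psi],\varphi\rangle=(-1)^t\Bigl(\sum_jb_j\Bigr)\int_XR^t\Phi\cdot\Psi\cdot\overline\varphi.\]
This gives the first assertion. The second follows from Theorem \ref{HK}.
\end{proof}

\subsection{Local test vectors}
For the rest of this section, $f$ is ordinary. Let $\alpha$ be the unit root of $Y^2-a_p(f)Y+p^{k-1}$, and let $\alpha'\neq\alpha$ be the other root. For $w\in\tau_p$, let $c_w$ be its Kirillov function multiplied by $|\cdot|^{-k/2}$. For small $|y|$ we have
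\[c_w(y)=\lambda_p(w)\,\alpha^{v_p(y)}+\lambda'_p(w)\,\alpha'^{\,v_p(y)}.\]
The functional $\lambda_p$ is non-zero and invariant under all $\mathbf n(b)$. It transforms under $a(y)$ by an unramified character $\chi$ of complex absolute value $|y|^{1/2}$.

\begin{lem}\label{test}
Let $\pi_1,\pi_2$ be irreducible tempered representations of $G(\Q_\ell)$, and let $\beta_\ell:\pi_1\otimes\pi_2\to\tau_\ell$ be a non-zero equivariant map.
\begin{enumerate}
\item The map $\beta_\ell$ is non-zero on $\cC\otimes\cC$.
\item If $\ell=p$, then $\lambda_p\bigl(\beta_p(1_{\Z_p^\times}\otimes1_{\Z_p^\times})\bigr)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose not. Let $B$ be the composite of $\beta_\ell$ with a smooth functional on $\tau_\ell$. For $v\in\cC$, the functional $B(v,\cdot)$ is smooth and kills $\cC$. It is therefore a vector of the contragredient of $\pi_2$ fixed by all $\mathbf n(b)$, so it is zero. Now for any $w\in\pi_2$, the smooth functional $B(\cdot,w)$ kills $\cC$, and it is zero for the same reason. Hence $\beta_\ell=0$, a contradiction.

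(2) The form $B=\lambda_p\circ\beta_p$ is non-zero, as $\beta_p$ is surjective. Its restriction to $\cC\otimes\cC$ is a distribution on $(\Q_p^\times)^2$. By invariance under the $\mathbf n(b)$, it is supported on $y_1+y_2=0$. By equivariance under the $a(y)$, there is a constant $c$ such that
\[B(v,w)=c\int_{\Q_p^\times}v(y)w(-y)\chi^{-1}(y)\,d^\times y\qquad(v,w\in\cC).\]
Since $\chi$ is unramified, it suffices to show that $c\ne0$.

Suppose $c=0$. For $v\in\cC$ and $w\in\pi_2$, we have $B(\mathbf n(b)v-v,w)=B(v,\mathbf n(-b)w-w)=0$. So $B$ vanishes on $\cC\otimes\pi_2$, and likewise on $\pi_1\otimes\cC$. It thus factors through the tensor product of the Jacquet modules. By temperedness, the eigenvalues of $a(p)$ on this tensor product have absolute value at most $p^{-1}$. But $|\chi(p)|=p^{-1/2}$, a contradiction.
\end{proof}

\subsection{The \texorpdfstring{$p$}{p}-adic functions}

\begin{prop}\label{interpolation}
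Let $(\pi_1^0,\pi_2^0)\in\cF_1\times\cF_2$ be a pair which is not null. For some $\cO$, there is an element $\cL\in(\T_1\widehat\otimes\T_2)\otimes\cO$ which vanishes at every null pair but not at $(\pi_1^0,\pi_2^0)$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We choose vectors. For $\eta_i\in C_c^\infty(\Q_S^\times,\Z)$ and $\pi\in\cF_i$, let $\Phi_{i,\pi}\in\pi\cap S_{k_i}$ be the form with coefficients
\[c(y)=\eta_i(y_S)\,1_{\Z_p^\times}(y_p)\,a_{m(y)}(\pi),\qquad m(y)=\prod_{\ell\notin S\cup\{p\}}\ell^{v_\ell(y)},\]
where $a_m=0$ for $m\notin\Z$. It is fixed by $K_0(p^r)$ for large $r$.

It is also fixed by an open compact subgroup $K'\subset G(\A_\fin^p)$ which does not depend on $\pi$. Indeed, at $\ell\in S$, a function in $\cC$ is a finite combination of dilates of functions $\psi1_{\Z_\ell^\times}$, with $\psi$ a character. Each of these is a combination of at most three fixed dilates of the twisted newvector of $\pi_\ell\otimes\psi^{-1}$, whose conductor is bounded in terms of $N$ and $\psi$.

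For $y\in(\A_\fin^p)^\times$, let $\lambda$ be the functional on $S_k$ given by projection to $\tau_\fin=\tau_p\otimes\tau_\fin^p$, followed by $w_p\otimes w^p\mapsto\lambda_p(w_p)c_{w^p}(y)$. Define
\[\cL(\pi_1,\pi_2)=\lambda\bigl([\Phi_{1,\pi_1},\Phi_{2,\pi_2}]\bigr).\]
This function vanishes at every null pair. For $(\pi_1^0,\pi_2^0)$, Theorem \ref{local}(1) shows that $\beta$ is a tensor product of non-zero local maps, which do not kill the spherical vectors outside $S\cup\{p\}$. By Lemma \ref{test}, we can choose $\eta_1,\eta_2$ and $y$ so that $\cL(\pi_1^0,\pi_2^0)\ne0$.

\textbf{Step 2.} We bound $\lambda$. On the finite-dimensional space $S_k^{K'K_0(p)}$, the functionals $\Phi\mapsto c_\Phi(z)$ span the dual. So on this space $\lambda(\Phi)=\sum_j\kappa_jc_\Phi(z_j)$, a finite sum. After rescaling $\lambda$, we may assume that $\alpha$ and all $\kappa_j$ lie in some $\cO$.

The operator $U_p$ sends level $K_0(p^{r+1})$ to level $K_0(p^r)$ for $r\ge1$. It preserves integrality of $c_\Phi$, and $\lambda(U_p\Phi)=\alpha\lambda(\Phi)$. If $\Phi$ has level $K'K_0(p^{r+1})$ and $c_\Phi$ takes values in $\Z_p$, it follows that
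\[\lambda(\Phi)=\alpha^{-r}\lambda(U_p^r\Phi)\in\cO.\]

\textbf{Step 3.} We apply duality. Let $\theta_i:\T_{i,n}\to\Z_p$ be linear. Write $\theta_i=\sum_\pi w_{i,\pi}\,\pi$ with $w_{i,\pi}\in\Qp$, and put $\Phi_i=\sum_\pi w_{i,\pi}\Phi_{i,\pi}$. The non-zero coefficients of $\Phi_i$ are of the form $\eta_i(z_S)\theta_i(T_{m(z)})\in\Z_p$, with $z_p\in\Z_p^\times$. By \eqref{bracket} and Step 2, we get $\lambda([\Phi_1,\Phi_2])\in\cO$.

This bilinear form in $(\theta_1,\theta_2)$ is an element of $\T_{1,n}\otimes\T_{2,n}\otimes\cO$, whose value at each point $(\pi_1,\pi_2)$ is $\cL(\pi_1,\pi_2)$. Such elements are determined by their values, so they are compatible as $n$ varies. Their limit is the required element.
\end{proof}

\section{Products of thick families}\label{sec4}

This section is devoted to the following theorem, which implies Theorem \ref{introproduct} by Lemma \ref{null}. Ordinarity plays no role here.

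\begin{thm}\label{product}
If $\cW_1\subseteq\cF_1$ and $\cW_2\subseteq\cF_2$ are thick, then some pair in $\cW_1\times\cW_2$ is not null.
\end{thm}

In Subsection \ref{kernels} we attach measures on $X\times X$ to the two sets. Subsections \ref{secQE} and \ref{secgraph} compute their limit on the Hecke correspondences. Subsection \ref{secRatner} shows that a certain integral vanishes if all pairs are null, and Subsection \ref{secpos} shows that it is positive.

\subsection{Spectral kernels}\label{kernels}
Let $K_S\subseteq\prod_{\ell\in S}K_\ell$ be a principal congruence subgroup of level divisible by $NN_f$, and put $K^\flat=K_S\prod_{\ell\notin S\cup\{p\}}K_\ell$. For $\pi\in\cF_1$, for $\pi\in\cF_2$ and for $\pi=\tau$, let $\pi^\flat\subset\bigotimes_{v\ne p}\pi_v$ be the space of $K^\flat$-fixed vectors of weight $k_1+2t$, $k_2$ and $k$, respectively. Put
\[\omega_\pi(h)=\sum_w\langle\pi(h)w,w\rangle=\prod_{v\ne p}\omega_{\pi_v}(h_v)\qquad(h\in H),\]
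where $w$ runs over an orthonormal basis of $\pi^\flat$. For fixed $K_S$, these functions are uniformly bounded. Define
\[e_{i,n}(x,y)=\sum_{\pi\in\cW_i}\sum_\phi\overline{\phi(x)}\phi(y),\]
where $\phi$ runs over an orthonormal basis of $\pi^\flat\otimes\pi_p^{K(n)}\subset L^2(X)$.

\begin{lem}\label{Bergman}
There is a constant $C_0$, depending on $K_S$, such that for all $x$ and $n$,
\[\int_X|e_{i,n}(x,y)|^2dy=e_{i,n}(x,x)\le C_0V_n.\]
\end{lem}

\begin{proof}
We must show that $|\phi(x)|^2\ll V_n$ for every unit vector $\phi$ in the span of the basis above. Such a vector is the convolution of a holomorphic unit vector $\Phi$ of the same level with a fixed function in $C_c(G(\R))$. So it suffices to bound $\Phi$, whose weight we denote by $\kappa$.

The level is normal in $G(\widehat\Z)$. After translating, we need only bound $y^\kappa|\Phi_1(z)|^2$ for $y=\operatorname{Im}z\ge\sqrt3/2$. Write $\Phi_1(z)=\sum_{m\ge1}b_me^{2\pi imz/w}$, where $w$ is the width of the cusp. The strip $0\le\operatorname{Re}z<w$, $\operatorname{Im}z\ge\frac12$ maps to the modular curve with absolutely bounded multiplicity. Integrating over the part with $2y/3\le\operatorname{Im}z\le5y/6$ gives
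\[wy^{\kappa-1}\sum_m|b_m|^2e^{-10\pi my/(3w)}\ll V_n.\]
By Cauchy--Schwarz,
\[y^\kappa|\Phi_1(z)|^2\ll V_n\frac yw\sum_{m\ge1}e^{-2\pi my/(3w)}\ll V_n.\qedhere\]
\end{proof}

Consider the complex measures
\[\mu_n=V_n^{-1}e_{1,n}(x,y)\,e_{2,n}(x,y)\,dx\,dy\]
on $X\times X$. By Lemma \ref{Bergman} and Cauchy--Schwarz, both marginals of $|\mu_n|$ are at most $C_0$ times Haar measure. Hence every subsequence of $(\mu_n)$ has a further subsequence which converges, against bounded continuous functions, to a finite measure.

\subsection{Independence of the base point}\label{secQE}
By a \emph{box} we mean a set $\Xi=\Xi_\Sigma\times\prod_{\ell\notin\Sigma\cup\{p\}}K_\ell\subset H$, where $\Sigma\supseteq S\cup\{\infty\}$ is a finite set of places not containing $p$, and $\Xi_\Sigma$ is compact. Every compact subset of $H$ lies in a box. Fix a box $\Xi$. For $n\ge r\ge2$ and $x\in X$, define $D_i(x)\in L^2(\Xi\times K(r))$ by
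\[D_i(x)(g)=V_n^{-1/2}e_{i,n}(x,xg),\qquad\text{and put}\quad D_i^{\mathrm{av}}=\int_XD_i(x)\,dx.\]

\begin{lem}\label{QE}
On any given compact subset of $X$, we have $\|D_i(x)\|^2\le C_0$ for all large $r$ and all $n\geq r$. Moreover, as $r\to\infty$, uniformly in $n\ge r$,
\[\int_X\|D_i(x)-D_i^{\mathrm{av}}\|\,dx\to0\qquad\text{and}\qquad\|D_i^{\mathrm{av}}\|^2\le C_0+o(1).\]
\end{lem}

\begin{proof}
We drop the indices $i$ and $n$.

\textbf{Step 1.} We truncate in the cusp. For a compact set $\Xi'\subset H$, let $N_r(x)$ be the number of $\gamma\in G(\Q)$ with $x^{-1}\gamma x\in\Xi'\Xi'^{-1}\times K(r)$. The map $g\mapsto xg$ from $\Xi'\times K(r)$ to $X$ is at most $N_r(x)$-to-one. By Lemma \ref{Bergman},
\begin{equation}\label{mass}
\int_{\Xi'\times K(r)}|e(x,xg)|^2dg\le C_0V_nN_r(x).
\end{equation}
On a compact subset of $X$, only finitely many $\gamma$ can occur, and $\gamma\ne1$ has non-trivial component at $p$. So $N_r=1$ there for large $r$. This proves the first assertion.

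At a point of height $y$ in the standard Siegel set, we have $N_2\ll y$. Indeed, $\gamma$ is represented by an integral matrix whose upper right entry is $O(y)$ and whose other entries are $O(1)$. Thus $N_2^{1/2}$ is integrable on $X$. Let $D'(x)$ be the nearest point to $D(x)$ in the closed ball of radius $C_0^{1/2}$. By \eqref{mass} and dominated convergence, $\int_X\|D-D'\|\to0$ as $r\to\infty$, uniformly in $n$. It remains to show that the variance of $D'$ tends to zero uniformly in $n$.

\textbf{Step 2.} We use a spectral gap. The functions $D$ and $D'$ are invariant under $K_q$ for all $q\notin\Sigma\cup\{p\}$. Let $A_q$ be the operator which averages over the $q+1$ neighbours in the tree $G(\Q_q)/K_q$, and let $o$ be the base vertex. On the orthogonal complement of the one-dimensional representations in $L^2(X)$, the norm of $A_q$ is $O(q^{-1/4})$ \cite[Theorem 9.3]{GJ}. On $\psi\circ\det$, it acts by $\psi(q)$. Only finitely many quadratic characters $\psi$ are unramified outside $\Sigma\cup\{p\}$.

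By Dirichlet's theorem, there are therefore arbitrarily large finite sets $\cQ$ of primes outside $\Sigma\cup\{p\}$ such that $|\cQ|^{-1}\sum_{q\in\cQ}A_q\le\frac12$ on functions of mean zero which are unramified outside $\Sigma\cup\{p\}$. The same holds for functions with values in a Hilbert space. Hence
\begin{equation}\label{gap}
\operatorname{Var}(D')\le\frac1{|\cQ|}\sum_{q\in\cQ}\int_X\frac1{q+1}\sum_{b\sim o}\|D'(x)-D'(xb)\|^2dx.
\end{equation}

\textbf{Step 3.} We use commutation with Hecke operators. Fix $q\in\cQ$, $x\in X$ and $g\in\Xi\times K(r)$; we may take $g_q=1$. For vertices $b,b'$ of the tree, put $E_x(b,b')=e(xb,xb'g)$. Each $\phi$ is an eigenfunction of $A_q$ with real eigenvalue, so $A_q$ acts in the same way on the two variables of $E_x$. Evaluating this identity at $(o,b)$, with $b\sim o$, gives
\[E_x(o,o)-E_x(b,b)=\sum_{b'\sim o,\ b'\ne b}E_x(b',b)-\sum_{b'\sim b,\ b'\ne o}E_x(o,b').\]
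By Cauchy--Schwarz,
\[\frac1{q+1}\sum_{b\sim o}|E_x(o,o)-E_x(b,b)|^2\le2\sum_{\substack{b,b'\sim o\\b\ne b'}}|E_x(b',b)|^2+2\sum_{d(o,b')=2}|E_x(o,b')|^2.\]

Let $C\subset X$ be compact. Choose a compact set $C'$, invariant under $K_q$ and containing $C\cup CK_qa(q)K_q$, for all $q\in\cQ$. Both sums on the right have $q(q+1)$ terms, and $G(\Q_q)$ is transitive on ordered pairs of vertices at distance two. So the integral of the right side over $x\in C$ is at most
\[4\int_{C'}\sum_{d(o,b')=2}|E_x(o,b')|^2dx.\]
Now integrate over $g$ and sum over $q$. The sets $\Xi K_qa(q^2)K_q$ are pairwise disjoint. We apply \eqref{mass} to their union, with $r$ so large that $N_r=1$ on $C'$. This gives
\[\sum_{q\in\cQ}\int_C\frac1{q+1}\sum_{b\sim o}\|D(x)-D(xb)\|^2dx\le4C_0.\]
Projection to a ball does not increase distances. Hence \eqref{gap} is at most $4C_0/|\cQ|+4C_0\operatorname{vol}(X\setminus C)$ for all large $r$ and all $n\geq r$. Since $\cQ$ and $C$ can be taken arbitrarily large, the lemma follows.
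\end{proof}

\subsection{The limit on the Hecke correspondences}\label{secgraph}
For $\ell\ne p$, let $\Omega_\ell$ be the space of irreducible tempered representations of $G(\Q_\ell)$ of conductor dividing $N$. It consists of finitely many discrete series and finitely many compact families of principal series, and $\omega_{\pi_\ell}(h_\ell)$ is continuous on it. The product $\Omega=\prod_{\ell\ne p}\Omega_\ell$ is compact and metrizable. Each $\pi\in\cF_i$ gives a point of $\Omega$. For a finite positive measure $m$ on $\Omega$, put
\[\omega_{i,m}(h)=\int_\Omega\omega_\pi(h)\,dm(\pi),\]
where the archimedean factor is the one belonging to $\cF_i$.

For an irreducible representation $\sigma$ of $K(r)/K(n)$, define
\[m_{i,\sigma}=\frac1{V_r\dim\sigma}\sum_{\pi\in\cW_i}\dim\operatorname{Hom}_{K(r)}(\sigma,\pi_p)\,\delta_\pi.\]
Let $P_{n,r}$ be the distribution of the pair $(m_{1,\sigma},m_{2,\bar\sigma})$ when $\sigma$ is chosen with probability $(\dim\sigma)^2V_r/V_n$.

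The multiplicity of $\sigma$ in the regular representation of $\cK/K(n)$ is $(V_r/V_2)\dim\sigma$. By Proposition \ref{module}, the masses of the $m_{i,\sigma}$ are therefore uniformly bounded. Let $c$ be as in Definition \ref{thick}. If $m_{i,\sigma}$ has mass less than $1/(2cV_2)$, then $\sigma$ contributes at least $(\dim\sigma)^2V_r/(2V_2)$ to the codimension in that definition. So such $\sigma$ have total probability $O(p^{-n})$.

Positive measures of bounded mass on $\Omega$ form a compact metrizable space. Choose a sequence of $n$ along which $P_{n,r}$ converges, for every $r$, to a limit $P_r$. Then choose a sequence of $r$ along which $P_r$ converges to a limit $P$. We record two facts: \emph{$P$ does not depend on $K_S$, and $P$ is carried by pairs of non-zero measures.}

For the given $K_S$, pass to a further subsequence of $n$ along which $\mu_n$ converges to a measure $\mu$. The map $X\times H\to X\times X$, $(x,h)\mapsto(x,xh)$, is continuous. It is injective, because an element of $G(\Q)$ with trivial component at $p$ is trivial. Let $\mathcal D$ be its image, a $\sigma$-compact set. We regard $\mu|_{\mathcal D}$ as a measure on $X\times H$.

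\begin{prop}\label{graph}
We have $\int\|\omega_{i,m_i}\|_{L^2(H)}^2\,dP(m_1,m_2)\le C_0$ for $i=1,2$, and
\[\mu|_{\mathcal D}=\nu(h)\,dx\,dh,\qquad\text{where}\quad\nu(h)=\int\omega_{1,m_1}(h)\,\omega_{2,m_2}(h)\,dP(m_1,m_2).\]
\end{prop}

\begin{proof}
For $h\in H$ and $u\in K(r)$, we have
\[\int_Xe_{i,n}(x,xhu)\,dx=V_r\sum_\sigma\dim\sigma\cdot\operatorname{tr}\sigma(u)\cdot\omega_{i,m_{i,\sigma}}(h).\]
By orthogonality of characters, for any box $\Xi$ and any $h\in\Xi$,
\begin{gather}
\|D_i^{\mathrm{av}}\|^2=\iint_\Xi|\omega_{i,m_i}(h')|^2\,dh'\,dP_{n,r},\notag\\
\int_{K(r)}D_1^{\mathrm{av}}(hu)D_2^{\mathrm{av}}(hu)\,du=\int\omega_{1,m_1}(h)\,\omega_{2,m_2}(h)\,dP_{n,r}.\label{orth}
\end{gather}
The first identity and Lemma \ref{QE} give $\iint_\Xi|\omega_{i,m_i}|^2\,dP\le C_0$ for every box. This proves the first assertion.

Let $b\in C_c(X\times H)$ be supported in $C\times\Xi$, with $C$ compact. Let $\Theta_r(x,y)$ be the sum of $b(x,h)$ over all $(h,u)\in H\times K(r)$ with $y=xhu$. The functions $\Theta_r$ are continuous and uniformly bounded. As $r\to\infty$, they converge pointwise to $b$ on $\mathcal D$ and to zero elsewhere. By dominated convergence and unfolding,
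\[\int_{\mathcal D}b\,d\mu=\lim_r\lim_n\int\Theta_r\,d\mu_n=\lim_r\lim_n\int_C\int_{\Xi\times K(r)}b(x,h)\prod_{i=1}^2D_i(x)(hu)\,dh\,du\,dx.\]
By Lemma \ref{QE} and Cauchy--Schwarz, we may replace $D_i(x)$ by $D_i^{\mathrm{av}}$ in the last expression. By \eqref{orth}, the limit is $\iint b(x,h)\nu(h)\,dx\,dh$.
\end{proof}

\subsection{Removing the rest of the limit}\label{secRatner}
For a function of $b\in\Q_p$, write $\mathbb E_j$ for its average over $p^{-j}\Z_p$.

\begin{lem}\label{equi}
Let $d\in\{1,2\}$ and $x=(x_1,\dots,x_d)\in G(\A)^d$. If $d=2$, assume that the image of $x$ in $X\times X$ is not in $\mathcal D$. Let $F$ be a bounded continuous function on $X^d$, invariant under an open subgroup of $G(\A_\fin^p)^d$. Then for almost every $\kappa\in K_p$,
\[\lim_{j\to\infty}\mathbb E_jF(x\kappa\mathbf n(b))=\int_{(\SL_2(\Q)\backslash\SL_2(\A))^d}F(sx\kappa)\,ds,\]
where $G(\Q_p)$ acts diagonally.
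\end{lem}

\begin{proof}
By strong approximation, $s\mapsto F(sx\kappa)$ is a function on $\Gamma\backslash\SL_2(\R\times\Q_p)^d$ for a $\{p,\infty\}$-arithmetic lattice $\Gamma$. We are averaging it over the unipotent subgroup $u_\kappa(b)=x_p\kappa\mathbf n(b)\kappa^{-1}x_p^{-1}$. The group $\SL_2(\R\times\Q_p)^d$ has no proper subgroup of finite index. By Theorem \ref{Ratner}, it suffices to show that for almost every $\kappa$, the line $\operatorname{Lie}u_\kappa$ lies in $\mathfrak p\otimes\Q_p$ for no proper $\Q$-subalgebra $\mathfrak p\subset\mathfrak{sl}_2^d$.

This line depends only on the image of $\kappa$ in $\mathbb P^1(\Q_p)$. Two distinct nilpotent lines generate $\mathfrak{sl}_2$. So if $\mathfrak p\otimes\Q_p$ contains the lines attached to two points of $\mathbb P^1(\Q_p)$, it contains the $x_p$-conjugate of the diagonal $\mathfrak{sl}_2$. For $d=1$ this is impossible. For $d=2$ the diagonal is a maximal subalgebra, so $\mathfrak p\otimes\Q_p$ is the graph of $\operatorname{Ad}(x_{2,p}x_{1,p}^{-1})$. Then $x_{2,p}x_{1,p}^{-1}\in\operatorname{Aut}(\mathfrak{sl}_2)(\Q)=G(\Q)$, which says that $x$ maps into $\mathcal D$. Thus each of the countably many $\mathfrak p$ excludes at most one point of $\mathbb P^1(\Q_p)$.
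\end{proof}

When $\omega_{1,m_1}$ and $\omega_{2,m_2}$ lie in $L^2(H)$, put
\[J_{K_S}(m_1,m_2)=\int_H\omega_{1,m_1}(h)\,\omega_{2,m_2}(h)\,\overline{\omega_\tau(h)}\,dh.\]

\begin{prop}\label{vanishing}
If every pair in $\cW_1\times\cW_2$ is null, then $\int J_{K_S}\,dP=0$.
\end{prop}

\begin{proof}
By Lemma \ref{null}, each $\mu_n$ annihilates the bounded functions $\varphi(x)\overline{\varphi'(y)}$ with $\varphi,\varphi'\in\tau\cap S_k$. So does $\mu$. Let $F(x,y)=\sum_\varphi\varphi(x)\overline{\varphi(y)}$, where $\varphi$ runs over an orthonormal basis of $\tau^\flat\otimes\tau_p^{K_p}$. Put
\[F_j(x,y)=\int_{K_p}\mathbb E_jF\bigl(x\kappa\mathbf n(b),y\kappa\mathbf n(b)\bigr)\,d\kappa.\]
This is a finite combination of the functions above. Hence $\int F_j\,d\mu=0$, and the $F_j$ are uniformly bounded.

Cusp forms have integral zero over $\SL_2(\Q)\backslash\SL_2(\A)$. By Lemma \ref{equi} with $d=2$, we get $F_j\to0$ outside $\mathcal D$. By the same lemma with $d=1$, applied to $x\mapsto F(x,xh)$,
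\[F_j(x,xh)\longrightarrow F_\infty(x,h):=\int_{\SL_2(\Q)\backslash\SL_2(\A)}F(sx,sxh)\,ds.\]
Moreover, $\int_XF_\infty(x,h)\,dx=\int_XF(x,xh)\,dx=\overline{\omega_\tau(h)}$. Dominated convergence, Proposition \ref{graph} and Fubini's theorem now give
\[0=\int_{\mathcal D}F_\infty\,d\mu=\int_H\nu(h)\overline{\omega_\tau(h)}\,dh=\int J_{K_S}\,dP.\qedhere\]
\end{proof}

\subsection{Positivity}\label{secpos}

\begin{prop}\label{positive}
Let $m_1,m_2$ be non-zero positive measures on $\Omega$ such that $\omega_{i,m_i}\in L^2(H)$ for every $K_S$. Then $J_{K_S}(m_1,m_2)\ge0$ for every $K_S$, with strict inequality for some $K_S$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We examine the local integrals
\[I_v(\pi_1,\pi_2)=\int_{G(\Q_v)}\omega_{\pi_{1,v}}\,\omega_{\pi_{2,v}}\,\overline{\omega_{\tau_v}}\qquad(v\ne p).\]
At every finite place one of the three representations is unramified, since $N$ is prime to $N_f$. By Theorem \ref{local}, $I_\ell$ is continuous and non-negative on $\Omega_\ell^2$. If $\ell\in S$, it is positive at any given point once $K_S$ is small enough. If $\ell\notin S$, it is positive everywhere.

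Let $w_i$ be the lowest weight vector of weight $k_i$ at $\infty$. By Schur orthogonality, $I_\infty$ is a positive multiple of the squared norm of the projection of $R^tw_1\otimes w_2$ to the space of lowest weight vectors of weight $k$. That space contains $\sum_j(-1)^jb_jR^jw_1\otimes R^{t-j}w_2$, whose terms are orthogonal and non-zero. So $I_\infty>0$.

Exhausting $H$ by the subgroups $\prod_{v\in\Sigma}G(\Q_v)\prod_{\ell\notin\Sigma\cup\{p\}}K_\ell$, we obtain
\begin{equation}\label{Euler}
J_{K_S}(m_1,m_2)=\lim_\Sigma\iint\prod_{v\in\Sigma}I_v\,dm_1\,dm_2\ge0.
\end{equation}

\textbf{Step 2.} We pass to the unramified places. For $\ell\notin S\cup\{p\}$, let $\Pl_\ell$ be the spherical Plancherel probability measure on $\Omega_\ell$. Since $\int\omega_{\pi_\ell}\,d\Pl_\ell=1_{K_\ell}$, both marginals of $I_\ell\cdot(\Pl_\ell\otimes\Pl_\ell)$ equal $\Pl_\ell$. Taking products over these $\ell$, put
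\[\Omega'=\prod\Omega_\ell,\qquad\Pl=\bigotimes\Pl_\ell,\qquad\varrho=\bigotimes I_\ell\cdot(\Pl_\ell\otimes\Pl_\ell).\]
Then $\varrho$ is a probability measure on $\Omega'\times\Omega'$, and both its marginals equal $\Pl$.

Let $m_i'$ be the image on $\Omega'$ of the measure $\dim\pi_S^{K_S}\cdot m_i\ge m_i$. The restriction $\omega_i'$ of $\omega_{i,m_i}$ to the group $H'$ of points supported outside $S\cup\{p,\infty\}$ is square-integrable. This is because $\omega_{i,m_i}$ is $K_S$-invariant and has a fixed archimedean factor. For $T$ in the spherical Hecke algebra of $H'$, with Satake transform $\widehat T$, we therefore have
\[\Bigl|\int\widehat T\,dm_i'\Bigr|=\Bigl|\int_{H'}T\omega_i'\Bigr|\le\|\omega_i'\|_2\,\|\widehat T\|_{L^2(\Pl)}.\]
The functions $\widehat T$ are dense in $C(\Omega')$. So $m_i'$ has a density in $L^2(\Pl)$.

Choose a point in the support of each $m_i$. By Step 1, we can find $K_S$, a number $\delta>0$ and open sets $B_i\subseteq\prod_{\ell\in S}\Omega_\ell$ such that $m_i(B_i\times\Omega')>0$ and $I_\infty\prod_{\ell\in S}I_\ell\ge\delta$ on $B_1\times B_2$. The image of $m_i|_{B_i\times\Omega'}$ on $\Omega'$ is at most $m_i'$, so it has a non-zero density $u_i\in L^2(\Pl)$.

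Let $u_i^\Sigma$ be the conditional expectation of $u_i$ given the coordinates in $\Sigma$. It converges to $u_i$ in $L^2(\Pl)$. By \eqref{Euler},
\[J_{K_S}(m_1,m_2)\ge\delta\lim_\Sigma\int u_1^\Sigma\otimes u_2^\Sigma\,d\varrho=\delta\int u_1\otimes u_2\,d\varrho.\]

\textbf{Step 3.} It remains to show that $\varrho(Y_1\times Y_2)>0$, where $Y_i=\{u_i>0\}$. Let $Y_i'$ be the set of values of the coordinates in $\Sigma$ over which the fibre of $Y_i$ has Plancherel measure greater than $\frac23$. By martingale convergence, both $Y_i'$ have positive measure for large $\Sigma$. Since the $I_\ell$ are positive, $Y_1'\times Y_2'$ has positive measure for the $\Sigma$-factor of $\varrho$.

The complementary factor of $\varrho$ has Plancherel marginals. Over each point of $Y_1'\times Y_2'$, it thus gives measure at least $\frac23+\frac23-1=\frac13$ to the product of the two fibres. Hence $\varrho(Y_1\times Y_2)>0$.
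\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Suppose that all pairs are null. There are countably many $K_S$, and $P$ is the same for all of them. By Proposition \ref{graph}, $P$-almost every $(m_1,m_2)$ satisfies the hypotheses of Proposition \ref{positive}. By Proposition \ref{vanishing} and non-negativity, almost every such pair has $J_{K_S}(m_1,m_2)=0$ for all $K_S$. This contradicts Proposition \ref{positive}.
\end{proof}

\section{The proof of the main theorem}\label{sec5}

We convert the weighted bounds of Section \ref{sec2} into counts of newforms, and then combine the preceding results.

\subsection{Removing the weights}

\begin{lem}\label{count}
Let $j\ge1$ and $n\le2j$. Every $\pi\in\cF_i(n)$ satisfies $d_j(\pi)\ge(p-1)p^{j-1}$.
\end{lem}

\begin{proof}
Let $w$ be the newvector of $\pi_p$. It is fixed by $K_0(p^{2j})$, so $a(p^j)w$ is fixed by $K(j)$. The Kirillov function of $a(p^j)w$ does not vanish on $p^{-j}\Z_p^\times$. Hence its translates under $\mathbf n(\Z_p)$ span a subspace of $\pi_p^{K(j)}$ in which every character of $\Z_p$ of order $p^j$ occurs.
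\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{product}, each product of minimal sets in $\cF_1\times\cF_2$ contains a pair which is not null. For each of these finitely many products, choose such a pair and a corresponding element $\cL$ as in Proposition \ref{interpolation}. Let $Z$ be the common zero set of these elements, taken over a common ring $\cO$.

The set $Z$ contains no product of minimal sets. It contains every null pair, and so, by Lemma \ref{null}, every pair with vanishing central value. Put $j=\max(2,\lceil n/2\rceil)$. By Proposition \ref{dichotomy}(2) and Lemma \ref{count},
\[\bigl|Z\cap(\cF_1(n)\times\cF_2(n))\bigr|\ll p^{5j-2j}\ll p^{3n/2}.\]
This proves (1). By Lemma \ref{count} again, a thin subset of $\cF_i$ has $O(p^{2j-j})=O(p^{n/2})$ members in $\cF_i(n)$. So (2) follows from Proposition \ref{dichotomy}(1).
\end{proof}

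\appendix
\section{Trilinear forms and unipotent flows}\label{app}

For ease of checking, we state here the theorems on periods and on dynamics that were used above.

\subsection{Trilinear forms}

\begin{thm}\label{local}
Let $\pi_1,\pi_2,\pi_3$ be irreducible tempered representations of $G(\Q_\ell)$.
\begin{enumerate}
\item The space $\operatorname{Hom}_{G(\Q_\ell)}(\pi_1\otimes\pi_2,\pi_3)$ has dimension at most one. If all three representations are unramified, a non-zero element does not kill the tensor product of the spherical vectors.
\item Matrix coefficients of unit vectors fixed by a given open subgroup are bounded by a constant multiple of the Harish-Chandra function, uniformly in the representation. The cube of that function is integrable.
\item If one of the representations is a principal series, the Hermitian form $\int_{G(\Q_\ell)}\langle gv,w\rangle\,dg$ on $\pi_1\otimes\pi_2\otimes\bar\pi_3$ is positive semi-definite and non-zero. If all three are unramified, it is positive on the spherical vector.
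\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is \cite[Theorems 1.1 and 1.3]{Pr}, and the bound in (2) is in \cite{CHH}. By \cite[Lemma 3.4.2]{MV}, the form in (3) is a positive multiple of the squared absolute value of a local Rankin--Selberg integral, which is not identically zero. Its unramified value is computed in \cite{Ic}.
\end{proof}

\begin{thm}[\cite{HK,Ic}]\label{HK}
Let $\pi_1,\pi_2,\pi_3$ be cuspidal representations of $G(\A)$ generated by holomorphic newforms. If $L(\frac12,\pi_1\times\pi_2\times\pi_3)=0$, then $\int_X\phi_1\phi_2\phi_3=0$ for all $\phi_i\in\pi_i$.
\end{thm}

\subsection{Unipotent flows}

\begin{thm}\label{Ratner}
Let $\mathbf G=\SL_2^d$, let $\Gamma\subset\mathbf G(\Q)$ be a $\{p,\infty\}$-arithmetic lattice in $\mathbf G(\R\times\Q_p)$, and let $u:\Q_p\to\mathbf G(\Q_p)$ be a one-parameter unipotent subgroup. There are a connected $\Q$-subgroup $\mathbf P\subseteq\mathbf G$ and a finite index subgroup $L\subseteq\mathbf P(\R\times\Q_p)$ containing $u(\Q_p)$ with the following property. For every bounded continuous function $F$ on $\Gamma\backslash\mathbf G(\R\times\Q_p)$, the averages $\mathbb E_jF(\Gamma u(b))$ converge to the integral of $F$ against the $L$-invariant probability measure on $\Gamma\backslash\Gamma L$.
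\end{thm}

\begin{proof}
Equidistribution in a homogeneous orbit closure is Ratner's theorem \cite{Ra}; see also \cite{MT}. The description of the orbit by a $\Q$-subgroup is due to Tomanov \cite[Theorems 1 and 2]{To}.
\end{proof}

\end{document}
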